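\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,hmargin=26mm,vmargin=28mm]{geometry}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Sym{\mathfrak{S}}
\def\cP{\mathcal{P}}
\def\cK{\mathcal{K}}
\def\cY{\mathcal{Y}}
\def\cJ{\mathcal{J}}
\def\cV{\mathcal{V}}
\def\one{\mathbf{1}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Spc{Spc}
\DeclareMathOperator\Spech{Spec^h}
\DeclareMathOperator\Projh{Proj^h}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\cone{cone}
\DeclareMathOperator\add{add}
\DeclareMathOperator\id{id}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\cx{cx}
\DeclareMathOperator\cha{char}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
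\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exmp}[equation]{Example}

\title[Tensor ideals of strict polynomial functors]{Derived functors, support varieties and tensor ideals of strict polynomial functors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18G80, 20G43, 20C30, 18G10, 55P20}
\keywords{Strict polynomial functors, Schur algebras, Balmer spectrum, Dold--Puppe derived functors, permutation modules}

\begin{document}

\begin{abstract}
We classify the thick tensor ideals of the bounded derived category of strict polynomial functors of degree $d$, over any field and over the integers. The cohomology ring of the unit is trivial in this category. We replace it by a ring $R$ formed from the weight $d$ homology of the Eilenberg--Mac Lane spaces $K(\Z,2n+2)$. We prove that the Dold--Puppe derived functors of any strict polynomial functor, taken over all suspensions, form finitely generated $R$-modules, and that the Balmer spectrum is the bihomogeneous projective spectrum of $R$. As an application, over a field these derived functors have a rational Poincar\'e series in two variables, and their rate of growth is given by complexities over symmetric groups.
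\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is a field or the ring $\Z$, and $d$ is a positive integer. Let $\cP_d$ be the category of strict polynomial functors of degree $d$ over $k$ with finitely generated values (\cite{FS}, \cite{Kr}). It is equivalent to the category of finitely generated modules over the Schur algebra $S_k(N,d)$ for any $N\geq d$. The internal tensor product of Krause \cite{Kr} makes
$$\cK:=D^b(\cP_d)$$
a tensor triangulated category. Its unit $\one$ is the divided power functor $\Gamma^d$.

\begin{dfn}(\cite{Ba1})
A \emph{thick ideal} of $\cK$ is a thick subcategory $\cJ$ with $\cJ\otimes\cK\subseteq\cJ$. A proper thick ideal $P$ is \emph{prime} if $X\otimes Y\in P$ forces $X\in P$ or $Y\in P$. The \emph{Balmer spectrum} $\Spc\cK$ is the set of primes. Its topology has the sets $\supp X:=\{P\mid X\notin P\}$ as a basis of closed sets.
\end{dfn}

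\begin{exmp}
The complexes which become acyclic under the Schur functor form a thick ideal. In general, a thick subcategory is an ideal exactly when it is stable under the substitution $X\mapsto X(k^2\otimes-)$, see Lemma \ref{basic}.
\end{exmp}

Classifying thick ideals is a basic problem for any tensor triangulated category, and it amounts to computing the Balmer spectrum. It was solved for representations of finite groups by Benson, Carlson and Rickard \cite{BCR}, for complexes of permutation modules by Balmer and Gallauer \cite{BG}, and for the polynomial functors of Goodwillie calculus by Arone, Barthel, Heard and Sanders \cite{ABHS}. For strict polynomial functors it has, to our knowledge, remained open. The model for an answer is the following theorem, in which $\Spech$ denotes the space of homogeneous prime ideals.

\begin{thm}\label{BCRthm}\emph{(\cite{BCR}, \cite{BIK}, \cite[Proposition 8.5]{Ba2})}
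Let $W$ be a finite group and $\kappa$ a field. There is a homeomorphism $\Spech H^*(W,\kappa)\to\Spc D^b(\kappa W)$, $\fp\mapsto Q_\fp$. A homogeneous class $\zeta$ lies in $\fp$ if and only if $\cone(\zeta)\notin Q_\fp$.
\end{thm}

The functor $\Gamma^d$ is projective, so $\Ext^*(\one,\one)=k$, and ordinary cohomology cannot play this role for $\cK$. We shall see that the role is played by the derived functors of Dold and Puppe.

\begin{dfn}(\cite{DP})
Let $S^1:=\Delta^1/\partial\Delta^1$ and $S^n:=(S^1)^{\wedge n}$, and let $\widetilde{k}[S^n]$ be the reduced free simplicial $k$-module on $S^n$. For $F\in\cP_d$ and a finitely generated free $k$-module $V$, set
$$L_iF(V,n):=\pi_iF\bigl(V\otimes\widetilde{k}[S^n]\bigr).$$
For a complex of functors we take the homology of the total complex. We put
$$R:=\bigoplus_{n,i\geq0}R_{n,i},\qquad R_{n,i}:=L_i\Gamma^d(k,2n).$$
\end{dfn}

By d\'ecalage and the Dold--Thom theorem, $R_{n,i}$ is the weight $d$ part of $H_{i+2d}(K(\Z,2n+2);k)$ (see \cite{To}). Its additive structure therefore goes back to Cartan \cite{Ca}. Derived functors have been computed for particular functors, such as symmetric and divided powers, and this is already intricate (see \cite{BMT}). Our first main result is a finiteness theorem for all functors at once.

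To state it we need some notation. For a partition $\rho$ of $d$, let $\ell(\rho)$ be its number of parts, let $m_q$ be the multiplicity of the part $q$, and put $W_\rho:=\prod_q\Sym_{m_q}$. A \emph{residue field} of $k$ is $k$ itself if $k$ is a field, and is $\Q$ or some $\F_p$ if $k=\Z$. A pair $(\kappa,\rho)$ is \emph{admissible} if $\kappa$ is a residue field and all parts of $\rho$ are powers of $\cha\kappa$. In characteristic zero this means $\rho=(1^d)$. Let $\Lambda$ be the set of partitions which occur in admissible pairs.

\begin{thm}\label{main1}
The smash product of spheres makes $R$ a bigraded $k$-algebra, graded commutative with respect to $i$. There are elements $x_\rho\in R_{1,2\ell(\rho)}$, for $\rho\in\Lambda$, with the following property. For every $X\in\cK$, every finitely generated free $k$-module $V$ and $\epsilon\in\{0,1\}$, the sum
$$\bigoplus_{n\geq0,\ i\in\Z}L_iX(V,2n+\epsilon)$$
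is an $R$-module which is finitely generated over $k[x_\rho\mid\rho\in\Lambda]$. In particular, $R$ is a finitely generated $k$-algebra.
\end{thm}

Let $\Projh R$ be the set of bihomogeneous prime ideals of $R$ which do not contain $\bigoplus_{n>0}R_{n,*}$, with the Zariski topology. In Section 3 we identify $R_{n,i}$ with $\Hom_\cK(\one[i],u^{\otimes n})$ for an invertible object $u$, so every bihomogeneous element of $R$ has a cone. The second main result computes the spectrum.

\begin{thm}\label{main2}
There is a homeomorphism
$$c:\Spc\cK\longrightarrow\Projh R,\qquad c(P)=\bigl\langle f\in R\text{ bihomogeneous}\bigm|\cone(f)\notin P\bigr\rangle .$$
As a set, this space is the disjoint union of the sets $\Spech H^*(W_\rho,\kappa)$ over all admissible pairs $(\kappa,\rho)$.
\end{thm}

For $X\in\cK$, let $\cV(X)\subseteq\Projh R$ be the support of the $R$-module $\bigoplus_{n,i}L_iX(k^d,2n)$. It is a closed set by Theorem \ref{main1}. The third main result is the classification.

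\begin{thm}\label{main3}
We have $c(\supp X)=\cV(X)$ for all $X\in\cK$. The assignment $\cJ\mapsto\bigcup_{X\in\cJ}\cV(X)$ is a bijection from the thick ideals of $\cK$ to the specialisation closed subsets of $\Projh R$. Moreover, for $X,Y\in\cK$:
\begin{enumerate}
\item $\cV(X\otimes Y)=\cV(X)\cap\cV(Y)$;
\item $X$ lies in the thick subcategory generated by $Y(k^d\otimes-)$ if and only if $\cV(X)\subseteq\cV(Y)$.
\end{enumerate}
\end{thm}

In Section 2 we attach to each admissible pair a functor $\Psi_{\kappa,\rho}:\cK\to D^b(\kappa W_\rho)$. Over a field, the functor for $\rho=(1^d)$ is the Schur functor. For $0\neq Y\in D^b(\kappa W)$, let $\cx Y$ be the largest Krull dimension of $H^*(W,\kappa)/\fp$ with $Y\notin Q_\fp$. For a module this is the usual complexity. The fourth main result is numerical.

\begin{thm}\label{main4}
Let $k$ be a field and $0\neq F\in\cP_d$.
\begin{enumerate}
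\item For every finite dimensional $V$, the series
$$\prod_{\rho\in\Lambda}\bigl(1-s^2t^{2\ell(\rho)}\bigr)\cdot\sum_{n,i\geq0}\dim L_iF(V,n)\,s^nt^i$$
is a polynomial in $s$ and $t$.
\item For large $n$ of a fixed parity, $\sum_i\dim L_iF(k^d,n)$ is a polynomial in $n$ of degree
$$\delta(F):=\max\bigl\{\cx\Psi_{k,\rho}(F)\bigm|\rho\in\Lambda,\ \Psi_{k,\rho}(F)\neq0\bigr\}.$$
\end{enumerate}
\end{thm}

The closest earlier work is \cite{BG}, and we owe two things to it. First, we use its description of the primes of permutation modules to see that our list of primes is complete. Second, Balmer and Gallauer introduced cohomology twisted by invertible complexes in order to describe the spectrum for elementary abelian groups. Miller \cite{Mi} carried this idea over to $p$-groups. The new point here is that a single invertible object suffices. The classes constructed in Proposition \ref{key} have no common zero and separate all primes, which gives both the finite generation and the topology. The link between derived functors and the Koszul--Ringel duality of $\cP_d$ is due to Touz\'e \cite{To}. Data of the same shape as our admissible partitions index the abelianizations of interpolated Young modules in the work of Ganapathy, Harman and Snowden \cite[Theorem B]{GHS}.

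Here is the plan of the paper. Section 2 models $\cK$ by permutation modules and lists its primes. Section 3 constructs the ring $R$ and the classes $x_\rho$, and proves Theorem \ref{main1}. Section 4 proves Theorems \ref{main2}, \ref{main3} and \ref{main4}, and describes the spectrum explicitly in odd characteristic $p$ when $d<p^2$.

\section{Young permutation modules and their fixed points}

In this section we show that every prime of $\cK$ comes from the cohomology of some group $W_\rho$.

Put $G:=\Sym_d$. For a set partition $\pi$ of $\{1,\dots,d\}$, let $\Sym_\pi$ be the Young subgroup preserving each block of $\pi$. A \emph{Young set} is a finite $G$-set all of whose stabilisers are Young subgroups. Let $\cY$ be the category of direct summands of the $kG$-modules $k\Omega$, where $\Omega$ is a Young set. An intersection of Young subgroups is a Young subgroup. So $\cY$ contains $k$ and is closed under tensor products and duals. It also contains $V^{\otimes d}$ for every finitely generated free $V$. The module
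$$E:=(k^d)^{\otimes d}$$
has every $k[G/\Sym_\pi]$ as a direct summand, so $\cY=\add E$.

We use the definition of $\cP_d$ in \cite{Kr}. Consider the category whose objects are the finitely generated free $k$-modules and whose morphisms from $U$ to $V$ are $\Hom_G(U^{\otimes d},V^{\otimes d})$. Then $\cP_d$ consists of the $k$-linear functors from this category to finitely generated $k$-modules. For $M\in\cY$ define $h_M\in\cP_d$ by
$$h_M(V):=(M\otimes V^{\otimes d})^G.$$
For $M=(U^*)^{\otimes d}$ this is the representable functor $\Gamma^{d,U}$. By Yoneda's lemma, $h$ is an equivalence from $\cY$ to the projective objects of $\cP_d$. The internal tensor product is the right exact extension of the rule $\Gamma^{d,U}\otimes\Gamma^{d,U'}=\Gamma^{d,U\otimes U'}$, so $h$ is symmetric monoidal (see also \cite{AR}). Schur algebras over fields and over $\Z$ have finite global dimension (\cite{AB}, \cite{Do}). Hence $h$ induces an equivalence of tensor triangulated categories
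$$K^b(\cY)\simeq\cK ,$$
by which we identify the two sides. In particular every $X\in\cK$ has a dual $X^*$, that is, $\cK$ is rigid. Also $E$ generates $\cK$ as a thick subcategory, and $X\otimes U^{\otimes d}$ is the complex of functors $X(U\otimes-)$.

\begin{lem}\label{basic}
\begin{enumerate}
\item The thick ideal generated by $Y\in\cK$ is the thick subcategory generated by $Y\otimes E$. A thick subcategory is an ideal if and only if it is stable under $X\mapsto X(k^2\otimes-)$.
\item Every thick ideal is radical, and is the intersection of the primes containing it.
\end{enumerate}
\end{lem}

\begin{proof}
For a thick subcategory $\mathcal{C}$ and $Y\in\cK$, the objects $Z$ with $Y\otimes Z\in\mathcal{C}$ form a thick subcategory. It is all of $\cK$ as soon as it contains $E$. Since $E$ is a summand of $(k^{2^j})^{\otimes d}$ when $2^j\geq d$, this proves (1). By rigidity $X$ is a summand of $X\otimes X^*\otimes X$, so thick ideals are radical. A radical thick ideal is an intersection of primes by \cite[Lemma 4.2]{Ba1}.
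\end{proof}

For each partition $\rho$ of $d$, fix a set partition $\pi_\rho$ with block sizes $\rho$. Write $\Sym_\rho:=\Sym_{\pi_\rho}$, and let $N_\rho$ be the group of all permutations which map blocks of $\pi_\rho$ to blocks of $\pi_\rho$. Then $N_\rho/\Sym_\rho=W_\rho$.

Let $(\kappa,\rho)$ be admissible. For a Young set $\Omega$, define the $\kappa W_\rho$-module
$$\Psi_{\kappa,\rho}(k\Omega):=\kappa\bigl[\Omega^{\Sym_\rho}\bigr].$$
A morphism $k\Omega\to k\Omega'$ is a $G$-invariant matrix. We send it to its submatrix indexed by the $\Sym_\rho$-fixed points, with entries read in $\kappa$.

\begin{lem}\label{Psi}
This rule defines a symmetric monoidal functor on $\cY$, and hence a tensor triangulated functor $\Psi_{\kappa,\rho}:\cK\to D^b(\kappa W_\rho)$.
\end{lem}

\begin{proof}
If $\rho=(1^d)$, the functor is base change. Otherwise let $p:=\cha\kappa$, and let $Q$ be a $p$-subgroup of $G$ whose orbits are the blocks of $\pi_\rho$. For example, $Q$ can be a Sylow subgroup of $\Sym_\rho$. A Young subgroup contains $Q$ if and only if it contains $\Sym_\rho$. Therefore
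\begin{equation}\label{fixed}
\Omega^Q=\Omega^{\Sym_\rho}\quad\text{for every Young set }\Omega .
\end{equation}
Consider an entry $\sum_y a(z,y)b(y,x)$ of a product of invariant matrices, where $x$ and $z$ are fixed by $Q$. The summand is constant on $Q$-orbits, so only the fixed $y$ contribute modulo $p$. Thus composition is respected. Taking fixed points commutes with products of $G$-sets, so the functor is symmetric monoidal. It extends to direct summands and to complexes.
\end{proof}

\begin{rem}
Let $k$ be a field of characteristic $p$ and $\rho=(p^{r_1},\dots,p^{r_\ell})$. Then $\Psi_{k,\rho}(V^{\otimes d})$ is the tensor product of Frobenius twists $T_\rho(V):=V^{(r_1)}\otimes\cdots\otimes V^{(r_\ell)}$. By Yoneda's lemma, $\Psi_{k,\rho}(X)$ is therefore the $k$-dual of $\mathbf{R}\!\Hom_{\cP_d}(X,T_\rho)$.
\end{rem}

We need the following two results.

\begin{thm}\label{BGthm}\emph{(\cite{BG})}
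Let $k$ be a field of characteristic $p>0$, and let $\cK(G)$ be the bounded homotopy category of direct summands of finitely generated permutation $kG$-modules. For a $p$-subgroup $Q$, let $\Psi^Q:\cK(G)\to D^b(k[N_G(Q)/Q])$ be induced by the Brauer construction $k\Omega\mapsto k[\Omega^Q]$. Then every prime of $\cK(G)$ is the preimage of a prime under some $\Psi^Q$.
\end{thm}

\begin{thm}\label{Bathm}\emph{(\cite[Theorems 1.3, 1.7]{Ba3})}
Let $\Phi:\mathcal{A}\to\mathcal{B}$ be a tensor triangulated functor between essentially small categories, with $\mathcal{A}$ rigid.
\begin{enumerate}
\item If $\Phi$ is faithful, then $\Spc\mathcal{B}\to\Spc\mathcal{A}$ is surjective.
\item If $\Phi$ has a right adjoint $U$, then the image of $\Spc\mathcal{B}\to\Spc\mathcal{A}$ is $\supp U(\one)$.
\end{enumerate}
\end{thm}

\begin{prop}\label{allprimes}
Every prime of $\cK$ has the form
$$P(\kappa,\rho,\fp):=\Psi_{\kappa,\rho}^{-1}(Q_\fp),$$
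where $(\kappa,\rho)$ is admissible and $\fp\in\Spech H^*(W_\rho,\kappa)$.
\end{prop}

\begin{proof}
By Theorem \ref{BCRthm}, it suffices to show that every prime $P$ is the preimage of a prime under some $\Psi_{\kappa,\rho}$. If $k$ is a field of characteristic zero, then $\Psi_{k,(1^d)}$ is an equivalence.

Let $k$ be a field of characteristic $p$. The inclusion $K^b(\cY)\to\cK(G)$ is faithful. By Theorems \ref{Bathm}(1) and \ref{BGthm}, $P$ is the preimage of a prime under the restriction of some $\Psi^Q$ to $\cK$. After conjugation we may assume that the orbits of $Q$ are the blocks of $\pi_\rho$, for an admissible pair $(k,\rho)$. Then $N_G(Q)\subseteq N_\rho$. By \eqref{fixed}, the restriction of $\Psi^Q$ to $\cK$ is $\Psi_{k,\rho}$ followed by restriction along $N_G(Q)/Q\to W_\rho$. This proves the claim over fields.

Finally let $k=\Z$. Reduction modulo a prime number $p$ is a tensor triangulated functor from $\cK$ to the corresponding category over $\F_p$. Its right adjoint is restriction of scalars, which sends the unit to $\Gamma^d/p\Gamma^d\cong\cone(p)$. If $\cone(p)\notin P$ for some $p$, we conclude by Theorem \ref{Bathm}(2) and the case of a field.

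Otherwise $P$ contains $\cone(m)$ for every integer $m\neq0$. We show that $P$ is then the kernel of $\Psi_{\Q,(1^d)}$, which is the preimage of the prime $0$ of $D^b(\Q G)$. If $\Q\otimes X$ is acyclic, then $m\cdot\id_X=0$ for some $m\neq0$. So $X$ is a summand of $X\otimes\cone(m)$ and lies in $P$. If $\Q\otimes X$ is not acyclic, then by semisimplicity $\Q$ is a summand of $\Q\otimes X\otimes X^*$. Hence some $m\cdot\id_\one$ with $m\neq0$ factors through $X\otimes X^*$. As $m\cdot\id_\one$ is invertible in $\cK/P$, we get $X\notin P$.
\end{proof}

Applying Lemma \ref{basic}(2) to the zero ideal, we obtain the following.

\begin{cor}\label{conservative}
If $\Psi_{\kappa,\rho}(X)=0$ for all admissible pairs, then $X=0$.
\end{cor}

\section{Finite generation of derived functors}

In this section we express derived functors as morphism groups in $\cK$, construct the classes $x_\rho$, and prove Theorem \ref{main1}.

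Let $C_n^{(\ell)}$ be the reduced normalised chain complex of $(S^n)^{\wedge\ell}$ over $k$. It has a basis of nondegenerate $\ell$-tuples of simplices of $S^n$ other than the base point. The complex vanishes above degree $n\ell$, and its homology is $k$, placed in degree $n\ell$. The group $\Sym_\ell$ permutes the coordinates. When $n$ is even it acts trivially on homology. Put $C_n:=C_n^{(d)}$. Its basis in each degree is a Young set, so $C_n\in K^b(\cY)=\cK$. We set $u:=C_2$.

\begin{lem}\label{spheres}
\begin{enumerate}
\item $C_n\otimes C_m\cong C_{n+m}$ in $\cK$.
\item $L_iX(V,n)\cong\Hom_\cK(\one[i],X\otimes V^{\otimes d}\otimes C_n)$ for all $X\in\cK$.
\item $\Psi_{\kappa,\rho}(C_n)=\kappa\otimes C_n^{(\ell(\rho))}$. In particular $\Psi_{\kappa,\rho}(u)\cong\kappa[2\ell(\rho)]$.
\item Each $C_n$ is invertible, and the symmetry of $u\otimes u$ is the identity.
\end{enumerate}
\end{lem}

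\begin{proof}
(1) We have $(S^n)^{\wedge d}\wedge(S^m)^{\wedge d}\cong(S^{n+m})^{\wedge d}$ as simplicial $G$-sets. The maps and homotopies of the Eilenberg--Zilber theorem are natural, hence $G$-equivariant.

(2) For $M\in\cY$ we have
$$h_M\bigl(V\otimes\widetilde{k}[S^n]\bigr)=\bigl(M\otimes V^{\otimes d}\otimes\widetilde{k}[(S^n)^{\wedge d}]\bigr)^G.$$
Normalisation is a natural homotopy equivalence, so it is equivariant too. For $X\in K^b(\cY)$ this gives $L_iX(V,n)=H_i((X\otimes V^{\otimes d}\otimes C_n)^G)$, which is the stated morphism group.

(3) The tuples fixed by $\Sym_\rho$ are those which are constant on the blocks of $\pi_\rho$. They form a copy of $(S^n)^{\wedge\ell(\rho)}$.

(4) By (3), each $\Psi_{\kappa,\rho}(C_n)$ has one dimensional homology. So every $\Psi_{\kappa,\rho}$ kills the cone of the evaluation $C_n^*\otimes C_n\to\one$, and this cone is zero by Corollary \ref{conservative}. It follows that $\End(u\otimes u)=\End(\one)=k$, so the symmetry is a scalar. If we forget the action of $G$, then $u$ becomes $k[2d]$. Hence the scalar is $1$.
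\end{proof}

For $X\in\cK$ define
$$\mathcal{H}(X):=\bigoplus_{n\geq0,\ i\in\Z}\Hom_\cK(\one[i],X\otimes u^{\otimes n}).$$
We call $n$ the \emph{twist} and $i$ the \emph{degree}. By Lemma \ref{spheres} we have $R=\mathcal{H}(\one)$ and
\begin{equation}\label{LH}
\bigoplus_{n,i}L_iX(V,2n+\epsilon)=\mathcal{H}(X\otimes V^{\otimes d}\otimes C_\epsilon).
\end{equation}
The tensor product of morphisms makes $R$ a ring and $\mathcal{H}$ a homological functor to bigraded $R$-modules. By Lemma \ref{spheres}(4), $R$ is graded commutative with respect to the degree. Note that $R_{0,*}=k$.

Let $f\in R_{n,i}$ with $i$ even. The module $\mathcal{H}(X\otimes u^{\otimes n})$ is the part $\mathcal{H}(X)_{\geq n}$ of twist at least $n$. Again by Lemma \ref{spheres}(4), the morphism $\id_X\otimes f$ induces multiplication by $f$. Omitting shifts of the grading, we get a long exact sequence of $R$-modules
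\begin{equation}\label{les}
\cdots\longrightarrow\mathcal{H}(X)\overset{f}{\longrightarrow}\mathcal{H}(X)_{\geq n}\longrightarrow\mathcal{H}(X\otimes\cone(f))\longrightarrow\cdots .
\end{equation}

For each admissible pair, fix an isomorphism $\Psi_{\kappa,\rho}(u)\cong\kappa[2\ell(\rho)]$. Then $\Psi_{\kappa,\rho}$ induces a ring homomorphism
$$\psi_{\kappa,\rho}:R\longrightarrow H^*(W_\rho,\kappa),\qquad\psi_{\kappa,\rho}(R_{n,i})\subseteq H^{2n\ell(\rho)-i}(W_\rho,\kappa).$$

We now produce elements of $R$ by transfer from diagonals. Let $\rho$ be a partition of $d$ with $\ell$ parts, and let $n\geq1$. Identify $C_{2n}^{(\ell)}$ with the subcomplex of $C_{2n}$ spanned by the tuples which are constant on the blocks of $\pi_\rho$. Let $\alpha$ be a $W_\rho$-invariant cycle of degree $i$ in $C_{2n}^{(\ell)}$. Then $\alpha$ is fixed by $N_\rho$, and
$$\tr(\alpha):=\sum_{g\in G/N_\rho}g\alpha$$
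is a $G$-invariant cycle. So it is a morphism $\one[i]\to C_{2n}\cong u^{\otimes n}$, that is, an element of $R_{n,i}$.

\begin{lem}\label{transfer}
Suppose that $i>2n(\ell-1)$. Let $(\kappa,\sigma)$ be admissible with $\ell(\sigma)\leq\ell$. Then $\Psi_{\kappa,\sigma}(\tr(\alpha))$ is $1\otimes\alpha$ if $\sigma=\rho$, and is zero otherwise.
\end{lem}

\begin{proof}
The functor $\Psi_{\kappa,\sigma}$ retains the part of $\tr(\alpha)$ supported on tuples which are constant on the blocks of $\pi_\sigma$. Suppose that such a tuple occurs in $g\alpha$. It is also constant on the blocks of $g\pi_\rho$. Hence it is constant on the blocks of the finest common coarsening $\pi$ of $g\pi_\rho$ and $\pi_\sigma$.

If $\pi$ has $\ell'$ blocks, the tuple is a nondegenerate $i$-simplex of $(S^{2n})^{\wedge\ell'}$. So $i\leq2n\ell'$, which forces $\ell'\geq\ell$. Since $\ell'\leq\ell(\sigma)\leq\ell$, we get $g\pi_\rho=\pi=\pi_\sigma$. This happens only if $\sigma=\rho$ and $g\in N_\rho$.
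\end{proof}

The next proposition is the main step in the proofs of all four theorems.

\begin{prop}\label{key}
\begin{enumerate}
\item For each $\rho\in\Lambda$ there is an element $x_\rho\in R_{1,2\ell(\rho)}$ such that, for every admissible pair $(\kappa,\sigma)$,
$$\psi_{\kappa,\sigma}(x_\rho)\in\kappa^\times\ \text{ if }\sigma=\rho,\qquad\psi_{\kappa,\sigma}(x_\rho)=0\ \text{ if }\sigma\neq\rho\text{ and }\ell(\sigma)\leq\ell(\rho).$$
\item Let $(\kappa,\rho)$ be admissible and let $\zeta\in H^*(W_\rho,\kappa)$ be homogeneous. Then there are $m\geq1$ and a bihomogeneous $f\in R$ with $\psi_{\kappa,\rho}(f)\in\kappa^\times\zeta^m$. If $k$ is a field, one can take $m=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\ell:=\ell(\rho)$ and $W:=W_\rho$.

(1) The complex $C_2^{(\ell)}$ vanishes above degree $2\ell$. So its cycles of degree $2\ell$ form the trivial $kW$-module of rank one. Let $\alpha$ be a generator and put $x_\rho:=\tr(\alpha)$. The map $1\otimes\alpha:\kappa[2\ell]\to\kappa\otimes C_2^{(\ell)}$ is a quasi-isomorphism. Now apply Lemma \ref{transfer}.

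(2) Classes of degree zero need no argument, so let $\zeta$ have positive degree. If $k=\Z$ and $\kappa=\F_p$, then some power of $\zeta$ is the reduction of an integral class. Indeed, the differentials of the Bockstein spectral sequence are derivations, and almost all of them vanish because $|W|$ annihilates $H^{>0}(W,\Z)$. So it suffices to treat the image in $H^e(W,\kappa)$ of a class $\xi\in H^e(W,k)$.

Choose $n$ with $2n\geq e+2$. Put $C:=C_{2n}^{(\ell)}$ and $i:=2n\ell-e$, so that $i\geq2n(\ell-1)+2$. Since $C\cong k[2n\ell]$ in $D(kW)$, we may view $\xi$ as an element of $\Hom_{D(kW)}(k[i],C)$.

Let $C'\subseteq C$ be the subcomplex of terms of degree at most $2n(\ell-1)$. A nondegenerate simplex of larger dimension has pairwise distinct coordinates, so $W$ acts freely on such simplices. Thus $C/C'$ is a bounded complex of finitely generated free $kW$-modules, and these have no higher cohomology. Consider the commutative square
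$$\begin{array}{ccc}
H_i(C^W)&\longrightarrow&H_i\bigl((C/C')^W\bigr)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Hom_{D(kW)}(k[i],C)&\longrightarrow&\Hom_{D(kW)}(k[i],C/C').
\end{array}$$
The right hand map is bijective by what we have just said. The horizontal maps are bijective because $C'$ lies in degrees at most $i-2$. Hence $\xi$ is represented by a $W$-invariant cycle $\alpha$ of degree $i$. By Lemma \ref{transfer}, $\psi_{\kappa,\rho}(\tr(\alpha))$ is the image of $\xi$, up to a nonzero scalar coming from the chosen isomorphisms.
\end{proof}

\medskip\noindent
\textbf{Proof of Theorem \ref{main1}:}
Let $A$ be the polynomial ring over $k$ on the symbols $x_\rho$, $\rho\in\Lambda$. It is noetherian, and it maps to the centre of $R$. By \eqref{LH}, it suffices to show that $\mathcal{H}(X)$ is a finitely generated $A$-module for all $X\in\cK$.

Let $x$ be one of the $x_\rho$. We claim that $\mathcal{H}(X)$ is finitely generated if $\mathcal{H}(X\otimes\cone(x))$ is. By \eqref{les}, the quotient $\mathcal{H}(X)_{\geq1}/x\mathcal{H}(X)$ embeds in $\mathcal{H}(X\otimes\cone(x))$, so it is finitely generated. The part of $\mathcal{H}(X)$ of twist zero is finitely generated over $k$. Hence $\mathcal{H}(X)/x\mathcal{H}(X)$ is finitely generated over $A$. Since $x$ has twist one, induction on the twist shows that lifts of bihomogeneous generators generate $\mathcal{H}(X)$. This proves the claim.

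Now put
$$Z:=\bigotimes_{\rho\in\Lambda}\cone(x_\rho).$$
For each admissible pair $(\kappa,\rho)$, the morphism $\Psi_{\kappa,\rho}(x_\rho)$ is invertible by Proposition \ref{key}(1). So $\Psi_{\kappa,\rho}(Z)=0$, and $Z=0$ by Corollary \ref{conservative}. Thus $\mathcal{H}(X\otimes Z)=0$. Using the claim to remove the factors of $Z$ one at a time, we find that $\mathcal{H}(X)$ is finitely generated. The case $X=\one$ gives the last assertion of the theorem. \qed

\section{The Balmer spectrum and the growth of derived functors}

In this section we compare the primes of $\cK$ with those of the noetherian ring $R$, and deduce the remaining main results.

\begin{lem}\label{inj}
The formula in Theorem \ref{main2} defines a continuous injective map $c:\Spc\cK\to\Projh R$. A bihomogeneous $f$ lies in $c(P)$ if and only if $\cone(f)\notin P$. The primes $P(\kappa,\rho,\fp)$ are pairwise distinct.
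\end{lem}

\begin{proof}
By Proposition \ref{allprimes}, any prime can be written as $P=P(\kappa,\rho,\fp)$. For bihomogeneous $f$, Theorem \ref{BCRthm} shows that $\cone(f)\notin P$ if and only if $\psi_{\kappa,\rho}(f)\in\fp$. Therefore
\begin{equation}\label{cP}
c(P)=\bigoplus_{n,i}\{f\in R_{n,i}\mid\psi_{\kappa,\rho}(f)\in\fp\}.
\end{equation}
This is a bihomogeneous prime ideal which does not contain $x_\rho$, so it lies in $\Projh R$. The preimage under $c$ of the zero set of $f$ is $\supp\cone(f)$. Hence $c$ is continuous.

It remains to recover $(\kappa,\rho,\fp)$ from $\fq:=c(P)$. The ideal $\fq\cap k$ determines $\kappa$. By Proposition \ref{key}(1), $\rho$ is the unique partition with the largest number of parts among the $\sigma\in\Lambda$ with $x_\sigma\notin\fq$. Finally, let $\zeta$ and $f$ be as in Proposition \ref{key}(2). Then $\zeta\in\fp$ if and only if $f\in\fq$. So $\fq$ determines $\fp$.
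\end{proof}

The next proof follows a familiar pattern for comparison maps under a noetherian hypothesis, compare \cite{Ba2} and \cite{La}.

\begin{prop}\label{support}
For every $X\in\cK$ we have $c(\supp X)=\cV(X)$.
\end{prop}

\begin{proof}
Fix $\fq\in\Projh R$. Let $S$ be the set of bihomogeneous elements of even degree outside $\fq$. It is a central multiplicative set, and it contains elements of positive twist. Write $\mathcal{H}_\fq:=S^{-1}\mathcal{H}$. Then $S^{-1}\mathcal{H}(Y)_{\geq n}=\mathcal{H}_\fq(Y)$ for all $Y$ and $n$. So for bihomogeneous $f$ of even degree, \eqref{les} becomes
\begin{equation}\label{locles}
\cdots\longrightarrow\mathcal{H}_\fq(Y)\overset{f}{\longrightarrow}\mathcal{H}_\fq(Y)\longrightarrow\mathcal{H}_\fq(Y\otimes\cone(f))\longrightarrow\cdots .
\end{equation}
Consider the thick ideal
$$\cJ_\fq:=\{Y\in\cK\mid\mathcal{H}_\fq(Y\otimes Y')=0\text{ for all }Y'\in\cK\}.$$
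Since $E$ generates $\cK$, it suffices to test $Y'=E$. By \eqref{LH}, we have $\fq\in\cV(Y)$ if and only if $Y\notin\cJ_\fq$. By \eqref{locles}, $\cJ_\fq$ contains $\cone(f)$ for all $f\in S$.

Suppose that $\fq=c(P)$ and $\fq\notin\cV(X)$. Then the coevaluation $\one\to X\otimes X^*$ is annihilated by some $f\in S$, say of twist $n$. By adjunction, $\id_X\otimes f=0$. So $X\otimes u^{\otimes n}$ is a summand of $X\otimes\cone(f)$, which lies in $P$ because $f\notin c(P)$. As $u$ is invertible, $X\in P$. This proves that $c(\supp X)\subseteq\cV(X)$.

Conversely, let $\fq\in\cV(X)$. Let $f_1,\dots,f_r$ be the squares of a finite set of bihomogeneous generators of $\fq$, and put
$$Z:=X\otimes\cone(f_1)\otimes\cdots\otimes\cone(f_r).$$
The ring $S^{-1}R$ has the unique maximal bihomogeneous ideal $S^{-1}\fq$, and every $\mathcal{H}_\fq(Y)$ is finitely generated over it by Theorem \ref{main1}. By the graded Nakayama lemma and \eqref{locles}, $\mathcal{H}_\fq(Y)\neq0$ implies $\mathcal{H}_\fq(Y\otimes\cone(f_j))\neq0$. Starting from $Y=X\otimes E$, we obtain $Z\notin\cJ_\fq$.

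By Lemma \ref{basic}(2), there is a prime $P\supseteq\cJ_\fq$ with $Z\notin P$. Then $X\notin P$. Also $\cone(f_j)\notin P$ for all $j$, so $\fq\subseteq c(P)$. If $f\notin\fq$ is bihomogeneous, then $\cone(f^2)\in\cJ_\fq\subseteq P$, so $f\notin c(P)$. Hence $\fq=c(P)\in c(\supp X)$.
\end{proof}

\medskip\noindent
\textbf{Proof of Theorem \ref{main2}:}
Since $\one$ is a summand of $E$, the module $\mathcal{H}(E)$ has $R$ as a summand. So $\cV(\one)=\Projh R$, and $c$ is surjective by Proposition \ref{support}. By Lemma \ref{inj}, $c$ is a continuous bijection. It maps each basic closed set $\supp X$ to the closed set $\cV(X)$, so it is a homeomorphism. The description of the underlying set follows from Proposition \ref{allprimes} and Lemma \ref{inj}. \qed

\medskip\noindent
\textbf{Proof of Theorem \ref{main3}:}
The first assertion is Proposition \ref{support}. By \cite[Theorem 4.10]{Ba1}, the map $\cJ\mapsto\bigcup_{X\in\cJ}\supp X$ is a bijection from the radical thick ideals to the unions of closed sets with quasi-compact complement. Its inverse sends a subset to the ideal of objects supported in it. All thick ideals are radical by Lemma \ref{basic}(2). By Theorems \ref{main1} and \ref{main2}, $\Spc\cK$ is a noetherian space, so the unions in question are the specialisation closed subsets. This proves the classification. Part (1) holds for $\supp$ by the definition of a prime. Part (2) follows from the classification and Lemma \ref{basic}(1). \qed

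\medskip\noindent
\textbf{Proof of Theorem \ref{main4}:}
For (1), apply the Hilbert--Serre theorem to the two modules of Theorem \ref{main1}, with $\epsilon=0$ and $\epsilon=1$.

For (2), fix $\epsilon$ and put $M:=\mathcal{H}(F\otimes E\otimes C_\epsilon)$. This module is finitely generated over a polynomial ring whose generators have twist one. Its Hilbert function with respect to the twist is therefore eventually a polynomial of degree $\dim M-1$, where $\dim$ denotes Krull dimension.

The minimal primes of $M$ are bihomogeneous. Since $C_\epsilon$ is invertible, Proposition \ref{support} shows that the support of $M$ in $\Projh R$ is $c(\supp F)$. This set is not empty, because $F\neq0$. Hence $\dim M$ is the maximum of $\dim R/\fq$ over the ideals $\fq=c(P(k,\rho,\fp))$ with $\Psi_{k,\rho}(F)\notin Q_\fp$.

For such a $\fq$, put $B:=H^*(W_\rho,k)/\fp$. By \eqref{cP}, the rule $f\mapsto\psi_{k,\rho}(f)\tau^n$, for $f$ of twist $n$, embeds $R/\fq$ in the polynomial ring $B[\tau]$. By Proposition \ref{key}, the image contains $\tau$, and for each homogeneous $\zeta\in B$ it contains some $\zeta\tau^n$. So $R/\fq$ and $B[\tau]$ are finitely generated commutative domains over $k$ with the same field of fractions. Thus $\dim R/\fq=\dim B+1$, and $\dim M-1=\delta(F)$. \qed

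\begin{exmp}
Let $k$ be a field of characteristic $p$. For $F(V)=V^{(1)}$, the derived functor $L_*F(V,n)$ is $V^{(1)}$, placed in degree $n$. So $\delta(F)=0$. At the other extreme, $\Psi_{k,\rho}(\Gamma^d)=k$ for all $\rho\in\Lambda$. By Quillen's theorem \cite{Qu}, its complexity is the $p$-rank of $W_\rho$. Hence $\delta(\Gamma^d)=\lfloor d/p\rfloor$, and $\delta(F)\leq\lfloor d/p\rfloor$ for every $F\in\cP_d$.
\end{exmp}

When the Sylow subgroups of $\Sym_d$ are abelian, the classes $x_\rho$ are coordinates on the spectrum.

\begin{cor}
Let $k$ be a field of odd characteristic $p$, let $d<p^2$, and put $w:=\lfloor d/p\rfloor$. Then
$$\Spc\cK\cong\Projh k[x_0,\dots,x_w],$$
where the variable $x_j$ has twist $1$ and degree $2d-2j(p-1)$.
\end{cor}

\begin{proof}
Here $\Lambda$ consists of the partitions $\rho_j:=(p^j,1^{d-pj})$ for $0\leq j\leq w$, where the exponents denote multiplicities. Put $x_j:=x_{\rho_j}$. The homomorphism $k[x_0,\dots,x_w]\to R$ is finite by Theorem \ref{main1}. So it induces a closed continuous map on $\Projh$, and it suffices to show that this map is bijective.

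By Proposition \ref{key}(1), the points $c(P(k,\rho_j,\fp))$ are exactly those at which $x_0,\dots,x_{j-1}$ vanish and $x_j$ does not. On this locus the map is induced by the graded homomorphism
$$k[x_{j+1}/x_j,\dots,x_w/x_j]\longrightarrow H^*(W_{\rho_j},k)_{\mathrm{red}}$$
given by $\psi_{k,\rho_j}$. This homomorphism is finite, because $\psi_{k,\rho_j}$ is surjective by Proposition \ref{key}(2).

The group $W_{\rho_j}=\Sym_j\times\Sym_{d-pj}$ has an elementary abelian Sylow $p$-subgroup of rank $a:=w-j<p$. By Swan's theorem \cite{Sw}, its cohomology is the ring of invariants of the normaliser in the cohomology of this subgroup. Modulo nilpotents, we get the symmetric polynomials in $y_1^{p-1},\dots,y_a^{p-1}$, where each $y_i$ has degree $2$. Thus source and target are both polynomial rings with generators in cohomological degrees $2(p-1),4(p-1),\dots,2a(p-1)$. A finite graded homomorphism between them is injective. It is then bijective, as the Hilbert series agree.
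\end{proof}

\begin{rem}
Our results concern the Schur algebras $S_k(N,d)$ with $N\geq d$ and their bounded derived categories. We do not treat the case $N<d$, nor localizing ideals of the unbounded derived category.
\end{rem}

\end{document}
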